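\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Qlb}{\overline{\mathbb Q}_l}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\sS}{\mathscr S}
\newcommand{\Gt}{\widetilde G}
\newcommand{\Kt}{\widetilde K}
\newcommand{\St}{\widetilde S}
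\newcommand{\Sb}{\overline S}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\dv}{\mathrm{div}}

\title{Trace functions on isogeny classes of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The theory of Langlands and Rapoport describes the points of a Shimura variety over a finite field, together with their Frobenius elements in the congruence tower, one isogeny class at a time. We study how the Frobenius elements of an isogeny class act on an arbitrary $l$-adic sheaf. For Shimura varieties with simple adjoint group, exceptional types included, we show in large characteristic that the trace function of any irreducible ramified sheaf of bounded complexity cancels, with a power saving, over almost every isogeny class. If the variety is compact or a curve, the only irreducible sheaves for which this can fail are those that become automorphic on a finite \'etale cover. As applications, we obtain Deligne's equidistribution theorem inside almost every isogeny class, an analogue modulo $p$ of Duke's theorem, and the effectivity of almost all isogeny classes on ramified covers.
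\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a Shimura variety of dimension $d$ with good reduction at $p$. The conjecture of Langlands and Rapoport \cite{LR} divides $S(\F_q)$ into isogeny classes and describes each of them as a double coset space. To each class is attached a Kottwitz triple \cite{Ko}, which records the conjugacy classes of Frobenius. Deciding which triples occur is the Honda--Tate problem for $S$. Lee \cite{Lee} gave effectivity criteria at special maximal parahoric level for groups that are quasi-split at $p$. The works of Kisin \cite{Ki17}, Kisin--Madapusi Pera--Shin \cite{KMS} and Kisin--Shin--Zhu \cite{KSZ} establish much of the expected picture in the Hodge and abelian type cases.

This theory computes Frobenius traces on automorphic local systems, because their trace functions are constant on isogeny classes. It says nothing about the other sheaves on $S$, such as those coming from ramified covers, from exponential sums, or from other families of varieties over $S$. One would like to know how much the isogeny class of a point determines about its Frobenius in such a sheaf. Deligne's theorem does not answer this directly. A typical isogeny class is expected to have only about $q^{d/2}$ elements, and it is not cut out by algebraic conditions of bounded degree.

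We show that the isogeny class determines almost nothing beyond what the theory of Langlands and Rapoport predicts.

To state this, let $(G,X)$ be a Shimura datum with $G^{\ad}$ simple over $\Q$. We assume that the connected center of $G$ has the same rank over $\Q$ and over $\R$; this holds for data of Hodge type and for adjoint data. Let $K=\prod_rK_r\subset G(\A_f)$ be a neat compact open subgroup, and let $S=\Gamma\backslash X^+$ be the neutral component of $\Sh_K(G,X)$. It is defined over a number field $E$ and has a canonical smooth model over $\cO_E[1/N]$ for some $N$ (Subsec.~\ref{ss:models}). All finite fields $\F_q$ below are $\cO_E[1/N]$-algebras. We write $p$ for the characteristic and $k$ for an algebraic closure.

An \emph{isogeny class} in $S(\F_q)$ is a class for the equivalence relation generated by the $\F_q$-points of the prime-to-$p$ Hecke correspondences. The letter $C$ always denotes such a class. By the triangle inequality, our estimates remain true for any coarser partition, for instance the partition by Kottwitz triples.

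Let $\cF$ be a lisse $\Qlb$-sheaf on a dense open subset $U$ of $S_{\F_q}$, and let $\tau_{\cF}$ be its trace function, extended by zero to $S(\F_q)$. We measure $(U,\cF)$ by its complexity in the sense of Sawin (Subsec.~\ref{ss:complexity}). If $\cF$ extends to a lisse sheaf on $S_k$ which is tame at infinity, it defines a representation of $\Gamma$. We call $\cF$ \emph{virtually automorphic} if it so extends and this representation agrees, on a subgroup of finite index, with an algebraic representation of the simply connected cover $\Gt$ of $G^{\der}$.

\begin{thm}\label{thm:main}
There is $\delta=\delta(S)>0$, and for every $c\ge1$ there is an integer $p_0=p_0(S,c)$, with the following property. Let $p>p_0$, and let $\cF$ be geometrically irreducible, pure of weight $0$, and of complexity at most $c$. Assume that one of the following holds:
\begin{itemize}
\item[(a)] $\cF$ is ramified along a divisor of $S_k$;
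\item[(b)] $S$ is a curve and $\cF$ is wildly ramified at a cusp;
\item[(c)] $\cF$ extends to a lisse sheaf on $S_k$, tame at infinity, and is not virtually automorphic.
\end{itemize}
Then
\begin{equation}\label{eq:main}
\sum_{C}\Big|\sum_{x\in C}\tau_{\cF}(x)\Big|\ \ll_{S,c}\ q^{\,d-\delta}.
\end{equation}
In particular, if $S$ is compact or a curve, then \eqref{eq:main} holds unless $\cF$ is virtually automorphic.
\end{thm}

Thus the mean value of $\tau_\cF$ on $C$ is $O(q^{-\delta/2})$, except for a set of classes containing $O(q^{d-\delta/2})$ points in total. Automorphic sheaves have to be excluded: if $\tau_\cF$ is constant on isogeny classes, the left side of \eqref{eq:main} has order $q^d$. For compact $S$ and for curves, the theorem is therefore a converse to the basic fact behind the Langlands--Kottwitz method. Among irreducible sheaves of bounded complexity in large characteristic, only the virtually automorphic ones can correlate with a function of the isogeny class.

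Our first application is Deligne's equidistribution theorem inside an isogeny class.

\begin{cor}\label{cor:ST}
Fix $c$ and a semisimple group $\mathbf H\subset\mathrm{GL}_m(\C)$, with maximal compact subgroup $\mathbf H_c$. Consider sheaves $\cF$ of weight $0$ and complexity at most $c$ whose arithmetic and geometric monodromy groups both equal $\mathbf H$. Assume that no proper closed normal subgroup of $\mathbf H$ contains the inertia groups along all the divisors of $S_k$. Let $\theta_x$ be the Frobenius conjugacy class of $x$ in $\mathbf H_c$. Then for every continuous class function $\varphi$ on $\mathbf H_c$, as $p\to\infty$,
\[
\sum_C\Big|\sum_{x\in C\cap U}\varphi(\theta_x)-|C|\int_{\mathbf H_c}\varphi\ \Big|=o(q^d).
\]
\end{cor}

For example, on the modular curve $Y(3)$, the normalized Kloosterman sums $\mathrm{Kl}(j(x);q)$ follow the Sato--Tate law as $x$ runs through almost any one isogeny class. Here we use that the Kloosterman sheaf has monodromy group $\mathrm{SL}_2$ and non-trivial unipotent inertia at $0$ \cite{Ka88}.

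The second application is an analogue of Duke's theorem \cite{Du}, in which the coordinates of the points are read in $\Z/p\Z$ instead of $\C$.

\begin{cor}\label{cor:box}
Let $f_1,\dots,f_m\in E(S)$ be such that $1,f_1,\dots,f_m$ are linearly independent over $E$. For $q=p$, put $f(x)=(f_i(x)/p)_i\in(\R/\Z)^m$ where this is defined. Then
\[
\sum_C\ \sup_{I}\ \Big|\#\{x\in C: f(x)\in I\}-\mathrm{vol}(I)\,|C|\Big|\ \ll\ p^{\,d-\delta}(\log p)^m,
\]
where $I$ runs through the boxes in $(\R/\Z)^m$.
\end{cor}

The third application extends the effectivity question from $S$ to varieties which dominate it.

\begin{cor}\label{cor:cover}
Let $f:Y\to S$ be a dominant morphism over $E$, with $Y$ geometrically irreducible of dimension $d+e$. Assume that $\Qb(Y)$ contains the function field of no connected finite \'etale cover of $S_{\Qb}$ of degree greater than $1$. Then, for a fixed integral model of $f$ and all large $p$,
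\[
\sum_C\Big|\#\{y\in Y(\F_q): f(y)\in C\}-q^e|C|\Big|\ \ll\ q^{\,d+e-\delta}.
\]
\end{cor}

If $f$ is generically finite of degree greater than $1$, a positive proportion of the points of $S(\F_q)$ usually fails to lift to $Y(\F_q)$. Nevertheless almost every isogeny class lifts, and with the expected multiplicity. The same is then true of almost every Kottwitz triple that is effective for $S$, where triples are weighted by their numbers of points.

We comment on the scope of these results. They concern almost all isogeny classes; we prove nothing about a prescribed class, and the exponent $\delta$ is small. The bound $p_0$ must depend on $c$. Indeed, on a modular curve the characters of the Igusa cover are ramified at the supersingular points, and their trace functions are constant on isogeny classes. When $S$ is non-compact and $d\ge2$, we do not treat sheaves which are lisse on $S_k$ but wild at infinity. Finally, the Langlands--Rapoport conjecture is neither used nor proved here. No moduli interpretation is used either, which is why exceptional types are allowed.

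The closest published work is of two kinds. Deligne's theorem \cite{De80} and the large sieve for Frobenius \cite{Kow} control Frobenius modulo small integers and at coarse archimedean scales. They apply to large unions of isogeny classes, and for a single class they give only upper bounds; see \cite{SS} for upper bounds in families of elliptic curves. Shankar and Tsimerman \cite{ST} proposed to treat the map from the points of a subvariety to isogeny classes as a random map. They proved a result of this kind in powers of the modular curve, where isogeny classes are product sets. Theorem \ref{thm:main} confirms this randomness for trace functions, without any product structure. It does not reach subvarieties of positive codimension.

The proof averages over Hecke correspondences $T_\ell$, with $\ell$ a small power of $q$. These preserve isogeny classes. After the Cauchy--Schwarz inequality, one is left with complete sums over Hecke correspondences, to which Deligne's theorem does apply. This step is modelled on the orthogonality criterion of K\'atai \cite{Kat} and Bourgain--Sarnak--Ziegler \cite{BSZ}, and on the use of amplification with trace functions by Fouvry, Kowalski and Michel \cite{FKM}. The geometric problem is to show that the translates of $\cF$ by $T_\ell$ and $T_{\ell'}$ are never isomorphic. Since $\ell$ and $\ell'$ grow with $q$, this cannot be checked in characteristic zero for one pair at a time and then spread out. The main point is Theorem \ref{thm:unstable}, which says that no divisor of bounded degree on $S_k$ is stable under the Hecke correspondences at any large prime $\ell$.

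This article is organized as follows. Section 2 collects preliminaries on integral models, Hecke correspondences and complexity. In Section 3 we prove the theorem on divisors. In Section 4 we show that distinct Hecke translates of a sheaf are orthogonal. Section 5 contains the averaging argument and the proofs of the results above.

\medskip
\noindent\textbf{Notations.}
We write $\Gt=\mathrm{Res}_{F/\Q}G_0$, with $F$ totally real and $G_0$ absolutely almost simple. The group $\Gt(\A_f)$ acts through its image in $G(\A_f)$, and $\Kt_r$ is the preimage of $K_r$ in $\Gt(\Q_r)$. Strong and real approximation for $\Gt$ \cite[Ch.~7]{PR} are used freely. The prime $l\ne p$ is reserved for coefficients, and we fix an isomorphism $\Qlb\simeq\C$. Implied constants may depend on $S$ and $c$, and in the corollaries on the data fixed in their statements.

\section{Hecke correspondences and complexity}

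\subsection{Integral models}\label{ss:models}

By our assumptions on the center and on $K$, the group $\Gamma=G(\Q)_+\cap K$ lies in $G^{\der}(\Q)$ and acts freely on $X^+$, and the tower of Shimura varieties is a $K$-torsor over $\Sh_K(G,X)$. We use the integral canonical models constructed by Kisin \cite{Ki10} in the abelian type case, and by Bakker, Shankar and Tsimerman \cite[Thm.~1.3 and \S\S1.2--1.3]{BST} in general. They provide an integer $N$ with the following properties.
\begin{itemize}
\item[(i)] The group $K_r$ is hyperspecial for $r\nmid N$. The variety $S$ has a smooth model $\sS$ over $\cO_E[1/N]$ with geometrically connected fibers. This model is the complement of a relative normal crossings divisor in a smooth proper scheme.
\item[(ii)] At each place over a prime $p\nmid N$, the prime-to-$p$ tower over $\Sh_K(G,X)$ extends to a tower of finite \'etale covers of the model, and the action of $G(\A_f^p)$ extends to this tower.
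\end{itemize}

Let $\Sb\subset\PP^n$ be the Baily--Borel compactification, embedded by a power of the canonical automorphic line bundle $\omega$ \cite{BB}. Its boundary has codimension at least $2$ if $d\ge 2$. After enlarging $N$, we may assume that the closure of $\Sb$ over $\cO_E[1/N]$ has geometrically normal fibers and contains $\sS$ as an open subscheme, and that the boundary has the same codimension in every fiber.

Let $R$ be the completed strict henselization of $\cO_E$ at a place over $p\nmid N$, with residue field $k$. By (i), the group $\pi_1(\sS_R)$ is the tame fundamental group of $S_k$, and both maps
\begin{equation}\label{eq:sp}
\widehat\Gamma=\pi_1(S_{\Qb})\longrightarrow\pi_1(\sS_R)\longleftarrow\pi_1(S_k)
\end{equation}
are surjective (\cite[Exp.~XIII]{SGA1}, \cite[Appendix A]{LO}). This is how a tame lisse sheaf on $S_k$ defines a representation of $\Gamma$.

Let $\St$ be the preimage of $S_k$ in the prime-to-$p$ tower. It is a $K^p$-torsor over $S_k$. In characteristic zero, $\Gt(\A_f^p)$ acts trivially on the set of connected components of the tower \cite[2.1]{De79}. By \eqref{eq:sp}, it also preserves each connected component of $\St$. We fix a geometric point $\tilde\eta\in\St(\Omega)$ over a geometric generic point $\eta$ of $S_k$.

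\begin{lem}\label{lem:generic}
If $h\in G(\A_f^p)$ fixes $\tilde\eta$, then $h_\ell$ is central for every $\ell\nmid Np$. Consequently, if $H\subset\Gt(\Q_\ell)$ is an unbounded subgroup, the image of $\tilde\eta H$ in $S(\Omega)$ is infinite.
\end{lem}

\begin{proof}
The connected component $\St^0$ of $\tilde\eta$ is an integral scheme, and $\tilde\eta$ lies over its generic point. So $h$ preserves $\St^0$ and acts trivially on it. Every $\kappa\in\Kt_\ell$ preserves $\St^0$, hence the commutator $[h,\kappa]=[h_\ell,\kappa]$ also acts trivially on $\St^0$. For $\kappa$ near $1$ this commutator lies in $K^p$, which acts freely. Thus $h_\ell$ centralizes an open subgroup of $G^{\der}(\Q_\ell)$, and so it is central.

If $h,h'\in H$ and the points $\tilde\eta h$, $\tilde\eta h'$ have the same image in $S(\Omega)$, the first assertion gives $h'\in Z(G)(\Q_\ell)hK_\ell$. The image of $H$ in $G^{\ad}(\Q_\ell)$ is unbounded, so $H$ meets infinitely many such cosets.
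\end{proof}

\subsection{The correspondences $S_\ell$}\label{ss:hecke}

Let $\cL$ be the set of primes $\ell\nmid N$ which split completely in a sufficiently large fixed number field $E'\supset E$. We first require that $E'$ splits $G$. For $\ell\in\cL$ we then have $K_\ell=\cG(\Z_\ell)$ with $\cG$ split reductive. Choose a place of $E'$ over $\ell$, and a cocharacter $\mu$ of $\cG$ in the class of the Hodge cocharacter. Put $g_\ell=\mu(\ell)$. We also require:
\begin{itemize}
\item[(1)] $\Gamma$ lies in the image of $\Gt(E')$;
\item[(2)] $g_\ell$ acts trivially on the set of geometric components of $\Sh_K(G,X)$, for all $\ell\in\cL$.
\end{itemize}
Condition (1) can be arranged because $\Gamma$ is finitely generated. For (2), the action of $g_\ell^{\pm1}$ on components is the image of a uniformizer at the chosen place under Deligne's reciprocity homomorphism \cite[2.4--2.6]{De79}. This is a continuous homomorphism from an id\`ele class group to a finite group, so it suffices that $E'$ contain the corresponding class field.

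In the rest of the paper, $\ell$ and $\ell'$ denote primes of $\cL$ different from $p$, unless we say otherwise. By (1), strong approximation and \eqref{eq:sp}, for $\ell\ne\ell'$,
\begin{equation}\label{eq:monodromy}
\text{$\pi_1(S_k)$ and $\Kt_\ell\times\Kt_{\ell'}$ have the same image in $K_\ell\times K_{\ell'}$.}
\end{equation}

Let $S_\ell$ be the preimage of $S$ at level $K\cap g_\ell Kg_\ell^{-1}$. By (2) there are two finite \'etale maps
\[
a,b:S_\ell\longrightarrow S,
\]
namely the projection and the map induced by $g_\ell$. They are defined over $\F_q$. The map $b$ identifies $S_\ell$ with the preimage of $S$ at level $K\cap g_\ell^{-1}Kg_\ell$.

As $\mu$ is minuscule, a geometric fiber of $a$ or of $b$ is the set of $\F_\ell$-points of a flag variety of $\cG$ of dimension $d$. So both maps have degree $O(\ell^d)$. By the Bruhat decomposition, $\Kt_\ell$ is transitive on such a fiber and has at most $w$ orbits on its square, where $w$ is the order of the Weyl group. From \eqref{eq:monodromy} we get:

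\begin{lem}\label{lem:components}
The variety $S_\ell$ is geometrically connected. The fiber products $S_\ell\times_{a,S,a}S_{\ell'}$ and $S_\ell\times_{b,S,b}S_{\ell'}$ are geometrically connected if $\ell\ne\ell'$, and have at most $w$ geometric components if $\ell=\ell'$. \qed
\end{lem}

For $\ell\neq\ell'$ we put $S_{\ell,\ell'}=S_\ell\times_{a,S,a}S_{\ell'}$. We write $b,b':S_{\ell,\ell'}\to S$ for the maps induced by $g_\ell$ and $g_{\ell'}$. Each of them identifies $S_{\ell,\ell'}$ with a cover of $S$ obtained by shrinking the level at $\ell$ and $\ell'$ only.

\begin{lem}\label{lem:birational}
Over $k$, the map $(a,b):S_\ell\to S\times S$ is birational onto its image. The closure of the image in $\PP^n\times\PP^n$ has degree $O(\ell^d)$.
\end{lem}

\begin{proof}
Since $a$ is \'etale, it suffices for the first claim to show that $b$ is injective on $a^{-1}(\eta)$. The points of this fiber are represented by $\tilde\eta\kappa$, with $\kappa\in K_\ell/(K_\ell\cap g_\ell K_\ell g_\ell^{-1})$. Suppose that $\kappa$ and $\kappa'$ give the same image under $b$. By Lemma \ref{lem:generic}, $\kappa'g_\ell K_\ell=z\kappa g_\ell K_\ell$ with $z$ central. Every character of $G_{\Q_\ell}$ takes a unit value at $z$. So $z$ lies in the maximal compact subgroup of the center, which is contained in $K_\ell$. Hence $\kappa$ and $\kappa'$ define the same point.

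In characteristic zero, $a$ and $b$ extend to finite maps of Baily--Borel compactifications, and $a^*\omega\simeq b^*\omega$. So the closure of the image has degree at most $2^d\deg(a)\deg(\Sb)$. The model of $S_\ell$ is flat, so its image over $k$ lies in the special fiber of the flat closure of the image in characteristic zero. This gives the second claim.
\end{proof}

Let $T_\ell\subset S\times S$ be the smooth locus of the reduced image of $S_\ell$ over $\F_q$. The finite birational map $(a,b)$ is an isomorphism over $T_\ell$, so $T_\ell$ is also a dense open subset of $S_\ell$. In particular, \emph{if $(x,y)\in T_\ell(\F_q)$, then $x$ and $y$ are in the same isogeny class}. We put
\begin{align*}
W_{\ell,\ell'}&=\{(x,y,y')\in S^3:\ (x,y)\in T_\ell,\ (x,y')\in T_{\ell'}\},\\
W'_{\ell,\ell'}&=\{(x,x',y)\in S^3:\ (x,y)\in T_\ell,\ (x',y)\in T_{\ell'}\}.
\end{align*}
These are dense open subsets of the two fiber products of Lemma \ref{lem:components}.

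\subsection{Complexity}\label{ss:complexity}

The complexity $c(A)$ of a complex $A$ on $\PP^n$ is the maximum, over $0\le m\le n$, of the sum of the Betti numbers of the restriction of $A$ to a geometric generic linear subspace of dimension $m$ \cite{QST}. A sheaf on a locally closed subset is first extended by zero. We say that $\cF$ on $U$ \emph{has complexity at most $c$} if this holds both for $\cF$ and for the constant sheaf on $U$. This bounds three elementary invariants:
\begin{itemize}
\item The rank of $\cF$ is at most $c$, as one sees by cutting $U$ down to points.
\item The divisorial part of $S\setminus U$ has degree at most $c$, as one sees by cutting $U$ down to a curve.
\item If $d=1$, the Swan conductors of $\cF$ are at most $c$, by the Grothendieck--Ogg--Shafarevich formula.
\end{itemize}

The main theorem of \cite[\S6]{QST} gives $c(A\otimes B)\ll c(A)c(B)$. It also bounds the complexity of duals, pullbacks and direct images in terms of the complexities of the sheaf, the varieties and the morphism. All the constants are independent of the characteristic.

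\begin{lem}\label{lem:betti}
There is a constant $\beta=\beta(S)$ with the following property. Let $\ell,\ell'\le 2M$, and let $\cF$ have complexity at most $c$. Then the sum of the compactly supported Betti numbers of each of $T_\ell$, $W_{\ell,\ell'}$ and $W'_{\ell,\ell'}$ is $O(M^\beta)$. The same is true of $W_{\ell,\ell'}$ with coefficients in $\mathrm{pr}_2^*\cF\otimes\mathrm{pr}_3^*\cF^\vee$, extended by zero.
\end{lem}

\begin{proof}
An irreducible projective variety of degree $\Delta$ is the intersection of the cones over it from general linear centers. These cones are hypersurfaces of degree at most $\Delta$, and they cut out the variety scheme-theoretically at its smooth points \cite[\S1]{Mu}. By the Jacobian criterion, the singular locus is therefore defined by equations of degree $O(\Delta)$.

By Lemma \ref{lem:birational}, each variety in the statement is thus a difference of two closed subsets of a fixed projective space, each defined by equations of degree $O(M^d)$. Taking general linear combinations, we may assume that the number of equations is bounded. For such sets, Katz's bound for the sum of Betti numbers \cite{Ka01} is polynomial in the degree. It applies equally to linear sections. So the constant sheaf on each of our varieties has complexity $O(M^\beta)$, with $\beta$ depending only on $n$ and $d$. The last assertion follows from the bounds for duals, pullbacks and tensor products.
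\end{proof}

\section{Divisors of bounded degree are not Hecke stable}

In this section $\ell$ may be any prime not dividing $Np$.

\begin{defn}
A reduced divisor $D$ on $S_k$ is \emph{$\ell$-stable} if its preimage $\widetilde D\subset\St$ is stable under some element of $\Gt(\Q_\ell)\setminus\Kt_\ell$.
\end{defn}

For example, the non-ordinary locus of a Siegel variety is $\ell$-stable for every $\ell$. Its degree grows with $p$.

\begin{thm}\label{thm:unstable}
For every $c$ there is $p_0$ such that, for all distinct primes $p,\ell>p_0$, no non-zero reduced divisor on $S_k$ of degree at most $c$ is $\ell$-stable.
\end{thm}

The strategy is to build rational functions from the translates of $D$ by finitely many fixed Hecke correspondences. If $D$ is $\ell$-stable, these functions are almost invariant under the correspondences at $\ell$, whatever $\ell$ is. The idea that many invariant divisors produce an invariant function is familiar in algebraic dynamics; see \cite{Ca}. Here we need $d$ independent functions.

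\subsection{Functions with divisor in a Hecke orbit}

Let $E_1\subset\C$ be a finitely generated extension of $E$, and let $D$ be a non-zero reduced divisor on $S_{E_1}$. For $h\in\Gt(\A_f)$, let $T_hD$ be the image of $D$ under the Hecke correspondence defined by $h$. It is an effective divisor on $S_{E_1}$.

\begin{lem}\label{lem:dense}
Every irreducible curve $Z\subset S_\C$ meets $\bigcup_hT_hD$ in an infinite set.
\end{lem}

\begin{proof}
Write $X^+=\prod_jX_j$ as a product of irreducible domains, and let $\widehat D\subset X^+$ be the preimage of $D$. Let $z\in X^+$ lie over a smooth point of $Z$, and let $v\neq0$ be a tangent vector at $z$ to the preimage of $Z$. Choose $j$ with $v_j\ne0$.

We claim that $\widehat D$ has a smooth point at which the conormal vector $\xi$ satisfies $\xi_j\ne0$. Otherwise $\widehat D$ is tangent to the factor $X_j$ at all its smooth points. By analytic continuation it is then a union of slices $X_j\times\{\mathrm{pt}\}$, so it is stable under the non-compact simple factor $G_j$ of $\Gt(\R)$ acting on $X_j$. It is also stable under the preimage $\widetilde\Gamma\subset\Gt(\Q)$ of $\Gamma$. By strong approximation, $\widetilde\Gamma G_j$ is dense in $\Gt(\R)$. As $\widehat D$ is closed, this gives $\widehat D=X^+$, which is absurd.

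Move such a point to $z$ by an element of $\Gt(\R)$. The isotropy group of $z$ in $G_j$ acts irreducibly on the tangent space of $X_j$, and its image contains the scalars of modulus one. Composing with a suitable element of this group, we can therefore arrange that $\xi(v)\ne0$. So for some $\gamma\in\Gt(\R)$, the hypersurface $\gamma\widehat D$ meets the preimage of $Z$ transversally at $z$.

A transversal intersection persists when $\gamma$ is perturbed. By real approximation, there are $\gamma\in\Gt(\Q)$ for which $\gamma\widehat D$ meets the preimage of $Z$ arbitrarily near $z$. For such $\gamma$, the image of $\gamma\widehat D$ in $S$ lies in $T_{\gamma^{-1}}D$. Hence the set in the statement is dense in $Z(\C)$.
\end{proof}

Let $\cU\subset E_1(S)^\times$ be the group of functions whose divisor on $\Sb$ is an integral combination of the closures of the divisors $T_hD$.

\begin{prop}\label{prop:functions}
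The group $\cU$ contains $d$ algebraically independent functions.
\end{prop}

\begin{proof}
Suppose that $u_1,\dots,u_e\in\cU$ is a maximal algebraically independent family and that $e<d$. Choose a point $x\in S(\C)$ over the generic point of $S_{E_1}$, and an irreducible curve $Z\subset S_\C$ through $x$ on which $u_1,\dots,u_e$ are constant. Every $u\in\cU$ is algebraic over $E_1(u_1,\dots,u_e)$, so it restricts to the non-zero constant $u(x)$ on $Z$.

No $T_hD$ contains $x$, so each $T_hD$ meets $Z$ in a finite set. By Lemma \ref{lem:dense}, we can choose inductively elements $h_1,h_2,\dots$ and points
\[
z_i\in Z\cap T_{h_i}D,\qquad z_i\notin T_{h_j}D\quad(j<i).
\]
The divisor class group of $\Sb_{E_1}$ is a quotient of the Picard group of a resolution, so it is finitely generated by the theorem of Lang and N\'eron \cite{LN}. Hence there is $u\in\cU$ with $\dv(u)=\sum_in_i\overline{T_{h_i}D}$, where the $n_i$ are almost all zero but not all zero. Let $i$ be the largest index with $n_i\ne0$. Near $z_i$ the divisor of $u$ is $n_iT_{h_i}D$. So $u$ or $u^{-1}$ is regular at $z_i$ and vanishes there. This contradicts the fact that $u$ is a non-zero constant on $Z$.
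\end{proof}

\subsection{Proof of Theorem \ref{thm:unstable}}

Reduced subschemes of $\PP^n$ of pure dimension $d-1$ and degree at most $c$ form a bounded family \cite[\S2]{Gr}. So there is a scheme $B$ of finite type over $\cO_E[1/N]$, with a flat family $(D_s)_{s\in B}$ of non-zero reduced divisors on the fibers of $\sS$, which contains all the divisors in the statement. We use noetherian induction on $B$. A component which does not dominate $\mathrm{Spec}\,\cO_E$ involves only one prime $p$. We may thus assume that $B$ is integral, with function field $E_1$ of characteristic zero, and it suffices to treat a dense open subset of $B$.

Apply Proposition \ref{prop:functions} to the generic member of the family. We get algebraically independent functions $u_1,\dots,u_d$, whose divisors involve finitely many elements $h_i$. Multiplying $h_i$ by an element of $\prod_r\Kt_r$ does not change $T_{h_i}$. So we may assume that all $h_i$ are trivial outside the primes dividing some multiple $N_1$ of $N$. After shrinking $B$, the integer $N_1$ is invertible on $B$, and at every geometric point $s$ the $u_j$ specialize to rational functions satisfying
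\[
du_1\wedge\dots\wedge du_d\ne0,\qquad \dv(u_j)=\sum_in_{ij}\overline{T_{h_i}D_s}\quad\text{on }\Sb_s.
\]
None of these choices depends on $\ell$.

Now let $s\in B(k)$ and $\ell\nmid N_1p$. Suppose that $\widetilde D_s$ is stable under $\gamma\in\Gt(\Q_\ell)\setminus\Kt_\ell$. The pullback of $T_{h_i}D_s$ to $\St$ is a sum of translates of $\widetilde D_s$ by elements of $\prod_{r\mid N_1}G(\Q_r)$, and these commute with $\gamma$. So the pullback of $\dv(u_j)$ to $\St$ is invariant under $\gamma$. Therefore $(u_j\circ\gamma)/u_j$ is a unit on the finite \'etale cover $S'$ of $S_k$ of level $K\cap\gamma K\gamma^{-1}$.

This unit is locally constant. If $d\ge2$, this is because $S'$ has a normal projective compactification with boundary of codimension at least $2$, namely the normalization of $\Sb_k$ in $S'$. If $d=1$, the function $u_j$ has no zero or pole at a cusp. Both maps $S'\to S_k$ are finite, so they carry cusps to cusps. The unit therefore has no zero or pole on the smooth completion of $S'$.

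Every element of $k^\times$ is a root of unity. So for some $m\ge1$, the functions $u_1^m,\dots,u_d^m$ on $\St$ are invariant under the group $H$ generated by $\Kt_\ell$ and $\gamma$. The rational map $(u_1^m,\dots,u_d^m):S_k\dashrightarrow\A^d$ is generically finite, and the image of $\tilde\eta H$ in $S(\Omega)$ lies in one geometric generic fiber of this map. So that image is finite. But $H$ is unbounded, since $\Kt_\ell$ is a maximal compact subgroup. This contradicts Lemma \ref{lem:generic}. \qed

\section{Distinct Hecke translates of a sheaf are orthogonal}

We return to primes $\ell,\ell'\in\cL\setminus\{p\}$. In this section sheaves are considered over $k$, and two sheaves are compared on an open set where both are lisse.

\subsection{Irreducibility}

\begin{lem}\label{lem:irred}
Let $V$ be an irreducible representation of $\pi=\pi_1(U_k)$ of dimension at most $c$. Let $\ell,\ell'>2c^2+1$ be distinct, and let $\pi'\subset\pi$ be the preimage of an open subgroup of $K_\ell\times K_{\ell'}$. Then $V$ is irreducible under $\pi'$. In particular, $b^*V$ and $b'^*V$ are irreducible on $S_{\ell,\ell'}$.
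\end{lem}

\begin{proof}
We first note that a non-trivial smooth representation of $\Kt_\ell$ has dimension at least $(\ell-1)/2$. Indeed, $\Kt_\ell$ is generated by its root subgroups, so one of them, isomorphic to $\Z_\ell$, has an eigenvector with a non-trivial character $\chi$. Acting by the coroot, we see that all the characters $t\mapsto\chi(s^2t)$ with $s\in\Z_\ell^\times$ occur. There are at least $(\ell-1)/2$ of these.

We may assume that $\pi'$ is normal in $\pi$. Then $V$ is semisimple under $\pi'$. By \eqref{eq:monodromy}, the space $\End_{\pi'}(V)$ is a smooth representation of $\Kt_\ell\times\Kt_{\ell'}$. Its dimension is at most $c^2$, so the action is trivial. Hence $\End_{\pi'}(V)=\End_\pi(V)=\Qlb$.
\end{proof}

\subsection{Orthogonality}

\begin{prop}\label{prop:orth}
For every $c$ there is $p_0$ with the following property. Let $p>p_0$, and let $\cF$ be a sheaf over $\F_q$ of complexity at most $c$. Assume that one of the following holds:
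\begin{itemize}
\item[(a)] every geometric Jordan--H\"older constituent of $\cF$ is ramified along a divisor of $S_k$;
\item[(b)] $\cF$ is geometrically irreducible and satisfies condition (b) of Theorem \ref{thm:main};
\item[(c)] $\cF$ is geometrically irreducible and satisfies condition (c) of Theorem \ref{thm:main}.
\end{itemize}
Then $\Hom(b^*\cF,b'^*\cF)=0$ on $S_{\ell,\ell'}$ over $k$, for all distinct $\ell,\ell'>p_0$.
\end{prop}

\begin{proof}
Take $p_0\ge 2c^2+1$ as in Theorem \ref{thm:unstable}, and write $g=g_\ell$ and $g'=g_{\ell'}$. Suppose that the conclusion fails. By Lemma \ref{lem:irred}, there are constituents $\sigma,\sigma'$ of $\cF$ with
\begin{equation}\label{eq:iso}
b^*\sigma\simeq b'^*\sigma'.
\end{equation}

(a) Let $D$ and $D'$ be the reduced divisors of $S_k$ along which $\sigma$ and $\sigma'$ ramify. Then $D$ is non-zero and has degree at most $c$. Since $b$ and $b'$ are \'etale, \eqref{eq:iso} gives $b^{-1}(D)=b'^{-1}(D')$. On $\St$ this reads
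\[
\widetilde D\,g^{-1}=\widetilde D'\,g'^{-1}.
\]
The right side is stable under $\Kt_\ell$, because $g'\in G(\Q_{\ell'})$. So $\widetilde D$ is stable under $g^{-1}\Kt_\ell\, g$. This group is not contained in $\Kt_\ell$, as $\mu$ is not central. Thus $D$ is $\ell$-stable, contrary to Theorem \ref{thm:unstable}.

(b) Here $\sigma=\sigma'=\cF$, the group $G^{\ad}$ is $\mathrm{PGL}_2$, and $(b,b')$ is the correspondence given by cyclic isogenies of degree $\ell\ell'$. Let $z$ be a cusp of $S$ at which $\cF$ is wild. Over $z$ there is a cusp $z'$ of $S_{\ell,\ell'}$ at which $b$ has ramification index $\ell\ell'$ and $b'$ is unramified. In terms of Tate curves, it is given by the isogeny between the curves with parameters $t^{\ell\ell'}$ and $t$. Since $\ell\ell'$ is prime to $p$, \eqref{eq:iso} gives
\[
\ell\ell'\le\ell\ell'\cdot\mathrm{Swan}_z(\cF)=\mathrm{Swan}_{z'}(b^*\cF)=\mathrm{Swan}_{b'(z')}(\cF)\le c .
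\]
This is a contradiction.

(c) We extend the representation of $\Gamma$, projectively, to an arithmetic group of higher rank. For finite quotients of $\mathrm{SL}_2(\Z)$, this idea goes back to Serre's work on Hecke operators for non-congruence subgroups; see \cite{Be}.

Again $\sigma=\sigma'=\cF$. This sheaf extends to $\sS_R$, and we also write $\sigma:\Gamma\to\mathrm{GL}(V)$ for the associated representation. The direct image under $a$ of the sheaf of homomorphisms from $b^*\sigma$ to $b'^*\sigma$ is lisse on $\sS_R$. So by \eqref{eq:sp}, the isomorphism \eqref{eq:iso} also holds over $\C$.

By condition (2) of Subsec.~\ref{ss:hecke}, we have $g\in\gamma K$ and $g'\in\gamma'K$ for some $\gamma,\gamma'\in G(\Q)_+$. On $X^+$, the maps $b$ and $b'$ are induced by $\gamma^{-1}$ and $\gamma'^{-1}$. Let $\Delta$ be the group of elements of $G(\Q)_+\cap G^{\der}(\Q)$ which lie in $K_r$ for all $r\ne\ell$ and in $g'K_{\ell'}g'^{-1}$. Put
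\[
\Delta_1=\Delta\cap K_\ell,\qquad \Delta_2=\Delta\cap gK_\ell g^{-1}.
\]
Then $\Delta_1\cap\Delta_2$ is the fundamental group of $S_{\ell,\ell'}(\C)$. The formulas
\[
\sigma_1(x)=\sigma(\gamma'^{-1}x\gamma'),\qquad\sigma_2(x)=\sigma(\gamma^{-1}x\gamma)
\]
define representations of $\Delta_1$ and $\Delta_2$. By \eqref{eq:iso}, after conjugating $\sigma_2$ we may assume that they agree on $\Delta_1\cap\Delta_2$.

By Lemma \ref{lem:irred} and \eqref{eq:sp}, $\sigma_1$ is irreducible on $\Delta\cap J$ for every open subgroup $J\subset K_\ell$. Let $\Lambda$ be the set of $y\in\Delta$ for which there is $A_y\in\mathrm{GL}(V)$ such that, for all sufficiently small $J$,
\[
\sigma_1(yxy^{-1})=A_y\,\sigma_1(x)\,A_y^{-1}\qquad(x\in\Delta\cap J).
\]
This is a group. By Schur's lemma, $y\mapsto A_y$ is a well-defined homomorphism $\Lambda\to\mathrm{PGL}(V)$. For $i=1,2$, the group $\Lambda$ contains $\Delta_i$, on which we may take $A_y=\sigma_i(y)$.

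Denote preimages in $\Gt(\Q)$ by a tilde, and let $H$ be the closure of $\widetilde\Lambda$ in $\Gt(\Q_\ell)=\prod_{\lambda\mid\ell}G_0(F_\lambda)$. By strong approximation, $H$ contains $\Kt_\ell$ and $g\Kt_\ell g^{-1}$, so it is open and unbounded. As $\widetilde\Lambda$ contains $\widetilde\Delta\cap\Kt_\ell$, we have $\widetilde\Lambda=\widetilde\Delta\cap H$. By a theorem of Tits \cite{Pr}, the only open unbounded subgroup of $G_0(F_\lambda)$ is the whole group. So $H$ projects onto some factor $G_0(F_\lambda)$. Its intersection with this factor is then open and normal, hence is the whole factor.

It follows that $\widetilde\Lambda$ contains a $\Sigma$-arithmetic subgroup of $G_0(F)$, where $\Sigma$ consists of $\lambda$ and the archimedean places. The sum of the ranks of $G_0$ at the places of $\Sigma$ is at least $2$. In this situation, Margulis' superrigidity theorem \cite[Ch.~VIII, Thm.~B]{Ma} says that a homomorphism from a $\Sigma$-arithmetic group to a linear algebraic group in characteristic zero agrees, on a subgroup of finite index, with an algebraic homomorphism from $\Gt$. Since $\Gt$ is simply connected, the resulting homomorphism to $\mathrm{PGL}(V)$ lifts to $\phi:\Gt_{\Qlb}\to\mathrm{SL}(V)$.

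On a subgroup of finite index of $\widetilde\Delta_1$ we therefore have $\sigma_1=\chi\otimes\phi$, where $\chi$ is a character with $\chi^{\dim V}=\det\sigma_1$. As $\cF$ is defined over a finite field, $\det\sigma$ has finite order \cite[1.3.4]{De80}. So $\chi$ has finite order, and $\cF$ is virtually automorphic. This contradicts the hypothesis.
\end{proof}

\section{Sums over isogeny classes}

\subsection{Averaging over Hecke correspondences}

\begin{prop}\label{prop:amplify}
Put $\delta=1/(5\beta+5)$, with $\beta$ as in Lemma \ref{lem:betti}. Let $\cF$ be pure of weight $0$ and satisfy the hypotheses of Proposition \ref{prop:orth}. Then \eqref{eq:main} holds.
\end{prop}

\begin{proof}
We may assume that $q$ is large in terms of $S$ and $c$. Put $M=q^{1/(2\beta+2)}$, so that $M^\beta q^{-1/2}=M^{-1}$. In this proof, $\ell$ and $\ell'$ run through the primes of $\cL\setminus\{p\}$ in $[M,2M]$. They all exceed $p_0$. By the Chebotarev theorem, their number $L$ satisfies $M/\log M\ll L\ll M$.

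Write $\tau=\tau_\cF$, so that $|\tau|\le c$. Define functions on $S(\F_q)$ by
\[
A_\ell(x)=\sum_{y:\,(x,y)\in T_\ell(\F_q)}\tau(y),\qquad B_\ell(y)=\#\{x:(x,y)\in T_\ell(\F_q)\},
\]
and put $A=\sum_\ell A_\ell$ and $B=\sum_\ell B_\ell$. The two coordinates of a point of $T_\ell(\F_q)$ lie in the same isogeny class. So for every $C$,
\[
\sum_{x\in C}A(x)=\sum_{y\in C}B(y)\tau(y)=L\sum_{y\in C}\tau(y)+\sum_{y\in C}(B(y)-L)\,\tau(y).
\]
We take absolute values and sum over $C$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
L\sum_C\Big|\sum_{y\in C}\tau(y)\Big|\ \le\ \#S(\F_q)^{1/2}\,\big(\|A\|+c\,\|B-L\|\big),
\end{equation}
where $\|\cdot\|$ is the $L^2$-norm for the counting measure on $S(\F_q)$. The isogeny classes no longer appear on the right side.

We estimate the two norms by the Grothendieck trace formula. For a sheaf of weights at most $0$, the eigenvalues of Frobenius on $H^i_c$ have modulus at most $q^{i/2}$ \cite[3.3.1]{De80}. By Lemma \ref{lem:betti}, in each of the sums below the cohomology in degrees less than $2d$ contributes $O(M^\beta q^{d-1/2})=O(q^d/M)$.

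Lemma \ref{lem:components} controls the top degree for constant coefficients. It gives
\[
\sum_yB_\ell(y)=\#T_\ell(\F_q)=q^d+O(q^d/M)
\]
and
\[
\sum_yB_\ell(y)B_{\ell'}(y)=\#W'_{\ell,\ell'}(\F_q)=
\begin{cases}q^d+O(q^d/M)&\text{if }\ell\ne\ell',\\ O(q^d)&\text{if }\ell=\ell'.\end{cases}
\]
We also have $\#S(\F_q)=q^d+O(q^d/M)$. Expanding the square, we obtain
\[
\|B-L\|^2=\sum_{\ell,\ell'}\sum_y(B_\ell(y)-1)(B_{\ell'}(y)-1)\ \ll\ Lq^d+L^2q^d/M\ \ll\ Lq^d .
\]

Since $\cF$ is pure of weight $0$, the trace function of $\cF^\vee$ is $\overline\tau$. So
\[
\sum_xA_\ell(x)\overline{A_{\ell'}(x)}=\sum_{(x,y,y')\in W_{\ell,\ell'}(\F_q)}\tau(y)\overline{\tau(y')}
\]
is the sum of the trace function of $b^*\cF\otimes b'^*\cF^\vee$. If $\ell=\ell'$, it is $O(q^d)$, because $\#W_{\ell,\ell}(\F_q)=O(q^d)$. If $\ell\ne\ell'$, the group $H^{2d}_c$ is dual, up to a Tate twist, to the geometric $\Hom(b^*\cF,b'^*\cF)$. This vanishes by Proposition \ref{prop:orth}, so the sum is $O(q^d/M)$. Hence $\|A\|^2\ll Lq^d$ as well.

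By \eqref{eq:CS}, the left side of \eqref{eq:main} is
\[
\ll q^dL^{-1/2}\ \ll\ q^{\,d-1/(4\beta+4)}(\log q)^{1/2}\ \ll\ q^{\,d-\delta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The estimate in cases (a), (b) and (c) is Proposition \ref{prop:amplify}. Suppose that $S$ is compact or a curve, and that neither (a) nor (b) holds. Then $\cF$ extends to a lisse sheaf on $S_k$ by purity of the branch locus, and it is tame at infinity. So either (c) holds or $\cF$ is virtually automorphic.
\end{proof}

\subsection{Equidistribution}

\begin{proof}[Proof of Corollary \ref{cor:ST}]
The complement of $U$ has $O(q^{d-1/2})$ rational points, by the trace formula for $U$ and for $S$. This settles the case of constant $\varphi$. By the Peter--Weyl theorem, it remains to treat the character of a fixed non-trivial irreducible representation $\rho$ of $\mathbf H$.

The sheaf $\rho(\cF)$ is geometrically irreducible and pure of weight $0$. It is a direct summand of a fixed tensor construction on $\cF$ and $\cF^\vee$, so its complexity is bounded in terms of $c$ and $\rho$. The kernel of $\rho$ is a proper closed normal subgroup, so $\rho(\cF)$ is ramified along a divisor of $S_k$. Now apply case (a) of Theorem \ref{thm:main}.
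\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:box}]
We may assume that $p$ is large, and discard the $O(p^{d-1})$ points at which some $f_i$ is undefined. The functions $1,f_1,\dots,f_m$ remain linearly independent modulo $p$. So for every non-zero $h\in\F_p^m$, the function $f_h=\sum_ih_if_i$ is non-constant. It therefore has a pole along a prime divisor of the normal projective variety $\Sb_k$. This divisor meets $S_k$, or else $d=1$ and it is a cusp.

The order of the pole is bounded independently of $h$ and $p$, so it is prime to $p$. Hence the Artin--Schreier sheaf with trace function $\exp(2\pi if_h(x)/p)$ is wildly ramified along the divisor. Its complexity is bounded independently of $h$ and $p$ \cite[\S7]{QST}. Case (a) or (b) of Theorem \ref{thm:main} gives
\[
\sum_C\Big|\sum_{x\in C}\exp(2\pi if_h(x)/p)\Big|\ll p^{\,d-\delta},
\]
uniformly in $h\neq0$. By the Erd\H{o}s--Tur\'an--Koksma inequality \cite[Thm.~1.21]{DT}, the supremum attached to $C$ in the statement is
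\[
\ll\ \frac{|C|}{p}+\sum_{0<\|h\|_\infty<p}\ \prod_{i=1}^m\frac1{\max(1,|h_i|)}\ \Big|\sum_{x\in C}\exp(2\pi if_h(x)/p)\Big|,
\]
where $h$ runs through $\Z^m$. Summing over $C$ proves the corollary.
\end{proof}

\subsection{Effectivity on ramified covers}

\begin{proof}[Proof of Corollary \ref{cor:cover}]
Replacing $Y$ by a dense open subset changes the left side by $O(q^{d+e-1})$. Using the algebraic closure of $E(S)$ in $E(Y)$, we may therefore assume that $f$ factors as
\[
Y\longrightarrow Z\stackrel{\nu}{\longrightarrow}U\subset S.
\]
Here $U$ is open and dense, $\nu$ is finite \'etale, $Z$ is geometrically connected, and the fibers of $Y\to Z$ are geometrically irreducible of dimension $e$. Write $\nu_*\Qlb=\Qlb\oplus\cF$.

We claim that every constituent of $\cF$ over $\Qb$ is ramified along a divisor of $S$. Let $I$ be the normal subgroup of the geometric Galois group of $\nu$ generated by the inertia groups along the divisors of $S$. The $I$-orbits on a fiber of $\nu$ define an intermediate cover. By purity it extends to a connected finite \'etale cover of $S_{\Qb}$, which has degree $1$ by hypothesis. So $I$ is transitive on the fiber, and $\cF$ has no non-zero $I$-invariant vector. This proves the claim.

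Spread out $Y$, the Galois closure of $\nu$, and its branch divisor. For large $p$, the geometric Galois group and the inertia groups are unchanged in characteristic $p$, and the fibers of $Y\to Z$ remain geometrically irreducible. The sheaf $\cF$ has weight $0$. Its complexity is bounded independently of $p$, since $\nu$ is defined by fixed equations. So $\cF$ satisfies hypothesis (a) of Proposition \ref{prop:orth}. By the Lang--Weil estimate for the fibers of $Y\to Z$,
\[
\#f^{-1}(x)(\F_q)=q^e\big(1+\tau_\cF(x)\big)+O(q^{e-1/2})\qquad(x\in U(\F_q)).
\]
We sum this over each isogeny class and apply Proposition \ref{prop:amplify}. The error terms, and the points outside $U$, contribute $O(q^{d+e-1/2})$ in total.
\end{proof}

\end{document}
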